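\documentclass{amsart}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\ddc}{dd^c}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Energy bounds for the $J$-flow and the dHYM flow]{Lower bounds of energy and logarithmic growth for the $J$-flow and the deformed Hermitian-Yang-Mills flow: boundary cases}
\author{Claude}
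\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a pair of K\"ahler classes on a compact K\"ahler manifold of dimension $n$ is $J$-nef if and only if the $\cJ$-functional is bounded from below. In that case the weak solution of the $J$-equation has finite energy and minimizes $\cJ$, and the potentials of the $J$-flow grow at most like $(\log t)^{n-1}$. On an explicit rational surface they grow exactly like $\log t$ and the weak solution is unbounded. The lower bound and the growth estimate also hold for the supercritical deformed Hermitian-Yang-Mills equation. The proof is a quantitative induction on subvarieties.
\end{abstract}

\maketitle

\section{Introduction}

In geometric invariant theory, a point is semistable exactly when its Kempf-Ness functional is bounded from below. For the moment map equations of K\"ahler geometry, this does not follow from the stable case by a limiting argument, because the lower bounds may degenerate at the boundary of the stable region. In this paper we control that degeneration for the $J$-equation and for the deformed Hermitian-Yang-Mills equation.

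Let $X$ be a compact connected K\"ahler manifold of dimension $n\ge2$, with K\"ahler forms $\chi$ and $\omega$. Write $\ddc=\sqrt{-1}\partial\bar\partial$ and $\chi_\varphi=\chi+\ddc\varphi$, and let $\cH$ be the set of smooth $\varphi$ with $\chi_\varphi>0$. The $\cJ$-functional of Donaldson \cite{Don} and X.~X.~Chen \cite{XChen} is defined on $\cH$ by
\[
\cJ(0)=0,\qquad d\cJ(\varphi)(w)=\int_Xw\,(\Lambda_{\chi_\varphi}\omega-c)\,\chi_\varphi^n,\qquad c=\frac{n\int_X\omega\wedge\chi^{n-1}}{\int_X\chi^n}.
\]
Its critical points solve the $J$-equation $\Lambda_{\chi_\varphi}\omega=c$. Its gradient flow is the $J$-flow
\[
\dot\varphi_t=c-\Lambda_{\chi_t}\omega,\qquad \chi_t=\chi_{\varphi_t},
\]
which exists for all time for every $\varphi_0\in\cH$ \cite{XChen2}.

\begin{defn}
The pair $([\chi],[\omega])$ is \emph{$J$-nef} if
\[
\int_V\left(c\,\chi^p-p\,\omega\wedge\chi^{p-1}\right)\ge0
\]
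for every subvariety $V\subset X$ of dimension $1\le p<n$. It is \emph{$J$-positive} if all these inequalities are strict.
\end{defn}

As conjectured in \cite{LS}, $J$-positivity is equivalent to the solvability of the $J$-equation \cite{GChen,DaP,Song}, and hence to the coercivity of $\cJ$ \cite{CS}. For a $J$-nef pair, Sj\"ostr\"om Dyrefelt \cite{SD} bounded $\cJ$ from below up to an arbitrarily small multiple of Aubin's functional. Murakami used that bound to prove weak convergence of the flow on surfaces, and pointed out in \cite[Subsection 2.1]{Mur} that a true lower bound was expected but not known. Our main theorem provides it in every dimension. We denote by $\cE^q$ the finite energy classes of $\chi$-psh functions \cite{GZ}. The functional $\cJ$ extends to $\cE^1$, continuously along monotone sequences (see \cite{BDL}).

\begin{thm}\label{thmmain}
The following are equivalent.
\begin{enumerate}[label={\upshape(\alph*)}]
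\item The pair $([\chi],[\omega])$ is $J$-nef.
\item The functional $\cJ$ is bounded from below on $\cH$.
\item The functional $\cJ$ has a minimizer in $\cE^1$.
\item Every $J$-flow satisfies $\|\varphi_t\|_\infty=O((\log t)^{n-1})$ as $t\to\infty$.
\item Some $J$-flow satisfies $\liminf_{t\to\infty}\|\varphi_t\|_\infty/t=0$.
\end{enumerate}
\end{thm}

More precisely, the flow obeys the following estimates.

\begin{thm}\label{thmflow}
Suppose that $([\chi],[\omega])$ is $J$-nef. There is a quasi-psh function $\psi\le-3$ such that every $J$-flow satisfies, for some constant $C$ and all $t\ge3$,
\begin{gather}
-C\left(\log\min\{t,-\psi\}\right)^{n-1}\le\varphi_t\le C,\label{eqC0}\\
\|\Lambda_{\chi_t}\omega-c\|_\infty^2\le C\,t^{-1}(\log t)^{n-1},\label{eqtrace}\\
\|d(\varphi_t-\varphi_\infty)\|_{L^1(\omega)}\le C\,t^{-1/5}.\label{eqrate}
\end{gather}
Here $\varphi_\infty$ is a minimizer of $\cJ$, and it belongs to $\cE^q$ for every $q<\infty$.
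\end{thm}

One cannot replace \eqref{eqC0} by a uniform bound.

\begin{thm}\label{thmexample}
On a blow-up of $\mathbb P^2$ at twelve points there is a $J$-nef pair for which every $J$-flow satisfies $C^{-1}\log t\le\osc\varphi_t\le C\log t$ for large $t$. The limit $\varphi_\infty$ is unbounded.
\end{thm}

\begin{remark}
\begin{itemize}
\item The exponent $n-1$ is thus optimal for $n=2$. Products with flat tori give growth of order $\log t$ in every dimension. We do not determine the optimal exponent for $n\ge3$.
\item Write $\cJ_\omega$ for $\cJ$. This functional is linear in $\omega$, and $\cJ_\chi$ is Aubin's functional $I-J$ up to a positive factor. The threshold $\Gamma=\sup\{\gamma\mid\inf(\cJ_\omega-\gamma\cJ_\chi)>-\infty\}$ was studied in \cite{SD}. Since $J$-nefness is a closed condition, Theorem \ref{thmmain} shows that the supremum is attained whenever $[\omega-\Gamma\chi]$ is K\"ahler. This includes every pair that is not $J$-positive.
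\end{itemize}
\end{remark}

For $J$-nef pairs, Murakami proved that $\chi_t$ converges as a current to the unique weak solution of the $J$-equation, first on surfaces \cite{Mur} and then in general \cite{Mur2}. Thus $\chi_{\varphi_\infty}$ is his solution. Fang and Ma \cite{FM} showed that it is smooth outside the $J$-null locus. Liu \cite{Liu}, in his proof of the conjecture of Datar, Mete and Song \cite{DMS}, obtained smooth convergence outside that locus, and uniform convergence of $\Lambda_{\chi_t}\omega$.

Our results concern the size of the potentials near the null locus. Uniform bounds are known when a smooth degenerate subsolution exists \cite{FLSW,FZ}. Without that hypothesis, the known estimates are relative to a barrier with logarithmic poles \cite{Liu} or to an envelope \cite{FLZZ}. Theorems \ref{thmflow} and \ref{thmexample} address the question of Fang and Ma on the boundedness of the weak solution (see \cite[Section 1.1]{FLZZ}): it can be unbounded, but only by a power of $\log(-\psi)$.

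The central estimate is the following effective form of the numerical criterion. Put $\ell(\varepsilon)=1+|\log\varepsilon|$.

\begin{thm}\label{thmkey}
If $([\chi],[\omega])$ is $J$-nef, there is a constant $C$ such that for every $\varepsilon\in(0,1]$ some $u_\varepsilon\in\cH$ satisfies
\[
\Lambda_{\chi_{u_\varepsilon}}\omega\le c+\varepsilon,\qquad\|u_\varepsilon\|_\infty\le C\,\ell(\varepsilon)^{n-1}.
\]
\end{thm}

The proof of Theorems \ref{thmmain} and \ref{thmflow} has three steps.
\begin{enumerate}[label={Step \arabic*}]
\item\label{stepbarrier} \textit{Barriers.} On a resolution of every subvariety of dimension at least two, we construct a singular potential that satisfies the cone condition strictly. We combine G.~Chen's twisted equation with a duality argument modelled on those of Chiose and Popovici \cite{Chi,Pop}. For barriers on $X$ itself, and a related duality theorem, see \cite{Liu,FLZZ}.
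\item\label{stepind} \textit{Induction on subvarieties.} We prove Theorem \ref{thmkey} by the extension and gluing scheme of \cite{DP,CT,GChen,Song}. The new point is to keep track of sizes. An $\varepsilon$-subsolution of size $m$ extends to a tube of radius $e^{-Cm/\varepsilon}$. It is glued using a barrier of weight $O(\varepsilon)$, so the gluing costs only $O(m)$. Summing over a geometric sequence of values of $\varepsilon$ loses one logarithm in each dimension.
\item\label{stepflow} \textit{From subsolutions to the lower bound.} The maximum principle gives \eqref{eqtrace}. On $\varepsilon$-subsolutions, $\cJ$ is $O(\varepsilon)$-Lipschitz for the sup norm. Hence $\cJ(u_\varepsilon)$ has a finite limit, and $\cJ$ decreases to that limit along every flow.
\end{enumerate}

The method also works for the deformed Hermitian-Yang-Mills (dHYM) equation. Let $\alpha$ be a smooth closed real $(1,1)$-form, and put $\theta_\omega(\alpha)=\sum_i\operatorname{arccot}\lambda_i$, where the $\lambda_i$ are the eigenvalues of $\omega^{-1}\alpha$. Assume that $\theta_0=\arg\int_X(\alpha+\sqrt{-1}\omega)^n$ lies in $(0,\pi)$. On $\cH_\pi=\{\varphi\in C^\infty(X)\mid\theta_\omega(\alpha_\varphi)<\pi\}$ we have the functional
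\[
\cJ_{\rm dHYM}(0)=0,\qquad d\cJ_{\rm dHYM}(\varphi)(w)=\int_Xw\operatorname{Im}\left(e^{-\sqrt{-1}\theta_0}(\alpha_\varphi+\sqrt{-1}\omega)^n\right)
\]
and the dHYM flow $\dot\varphi_t=\cot\theta_\omega(\alpha_{\varphi_t})-\cot\theta_0$ of Fu, Yau and Zhang \cite{FYZ}. We call $[\alpha]$ \emph{semistable} if
\[
\inf_\varphi\max_X\theta_\omega(\alpha_\varphi)\le\theta_0 .
\]
This holds when $[\alpha]$ is a limit of classes containing supercritical dHYM solutions, and such classes are characterized numerically in \cite{GChen,CLT}. For $n=2$, Yau's theorem shows that semistability is equivalent to the nefness of $[\alpha-\cot\theta_0\,\omega]$, which is the hypothesis of \cite{Mur}.

\begin{thm}\label{thmdhym}
If $[\alpha]$ is semistable, then $\cJ_{\rm dHYM}$ is bounded from below on $\cH_\pi$, and every dHYM flow starting in $\cH_\pi$ satisfies $\|\varphi_t\|_\infty=O((\log t)^{n-1})$. If $[\alpha]$ is not semistable, every such flow satisfies $\liminf_{t\to\infty}\|\varphi_t\|_\infty/t>0$.
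\end{thm}

Subsection \ref{seccone} contains the linear algebra and a regularization lemma. Subsections \ref{secbarrier}, \ref{secind} and \ref{secflow} carry out \ref{stepbarrier}, \ref{stepind} and \ref{stepflow}. Theorem \ref{thmexample} is proved in Subsection \ref{secexample}, and Theorem \ref{thmdhym} in Section \ref{secdhym}.

\section{The \texorpdfstring{$J$}{J}-flow}

Constants denoted by $C$ may change from line to line. They never depend on the parameters $\varepsilon,\delta$ or on time.

\subsection{Cones and regularization}\label{seccone}
We identify real $(1,1)$-forms with Hermitian forms. Let $\omega\ge0$ and $A>0$ be Hermitian forms on a vector space of dimension $p\le n$, and let $\mu_1\le\dots\le\mu_p$ be the eigenvalues of $A^{-1}\omega$. With $g(\mu)=\mu$, put
\begin{align*}
Q_\omega(A)&=\sum_{i\ge1}g(\mu_i),&\cQ(\omega)&=\{A>0\mid Q_\omega(A)\le c\},\\
P_\omega(A)&=\sum_{i\ge2}g(\mu_i),&\cP(\omega)&=\{A>0\mid P_\omega(A)\le c\}.
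\end{align*}
We use $P$ only when $p\ge2$. Both functions decrease in $A$ and increase in $\omega$. By interlacing, $P_\omega(A)$ is the maximum of $Q_{\omega|_H}(A|_H)$ over hyperplanes $H$. On a manifold, membership in $\cP(\omega)$ or $\cQ(\omega)$ is meant pointwise.

We keep the letter $g$ for the sake of Section \ref{secdhym}. Subsections \ref{seccone}--\ref{secind} use only Lemma \ref{lemtwist} below and the following properties.
\begin{enumerate}[label={\upshape(G\arabic*)}]
\item\label{G1} The function $g$ is smooth on $[0,\infty)$, $g(0)=0$, $g'$ is positive and bounded, and $c=g(\mu_*)$ for some $\mu_*>0$.
\item\label{G2} The sets $\cP(\omega)$ and $\cQ(\omega)$ are convex.
\item\label{G3} For every $\varepsilon>0$ there is $v\in C^\infty(X)$ with $\chi+\varepsilon\omega+\ddc v\in\cQ(\omega)$.
\end{enumerate}
Property \ref{G2} follows from the convexity of $A\mapsto\operatorname{tr}(A^{-1}\omega)$. For \ref{G3} we use \cite[Theorem 1.1]{GChen}: the $J$-equation is solvable if and only if $\cJ$ is coercive, if and only if there is $\varepsilon>0$ such that $\int_V((c-(n-p)\varepsilon)\chi^p-p\,\omega\wedge\chi^{p-1})\ge0$ for all subvarieties $V$, where $p=\dim V$. If $([\chi],[\omega])$ is $J$-nef, this applies to $([\chi],[\omega+\varepsilon\chi])$, whose constant is $c+n\varepsilon$. We get $v\in\cH$ with $(1+n\varepsilon/c)\chi_v\in\cQ(\omega)$, and \ref{G3} follows.

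\begin{lem}\label{lemalg}
There are $\kappa\in(0,1)$ and $C$, depending only on $n,g,c$, with the following properties. Let $0\le\omega\le\eta$ with $\eta>0$, let $0<s\le1$, and let $F$ be $P$ or $Q$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item\label{a1} If $F_\omega(A)\le c$ and $0\le\omega'\le\omega+\kappa s^2\eta$, then $F_{\omega'}(A+s\eta)\le c-\kappa s$.
\item\label{a2} If $F_\omega(A)\le c$ and $s\le\kappa$, then $A-s\omega>0$ and $F_\omega(A-s\omega)\le F_\omega(A)+s/\kappa$.
\item\label{a3} If $A\in\cP(\omega)$, $B\ge0$, and $\eta^{-1}B$ has an eigenvalue at least $1/(\kappa^2s)$, then $A+s\eta+B\in\cQ(\omega)$.
\item\label{a4} If $A\in\cQ(\omega)$, $f$ is a linear map into the given space, and $B>0$ on the source of $f$, then $f^*A+B\in\cQ(f^*\omega)$.
\item\label{a5} Let $H$ be a subspace, and write $\eta=\eta|_H\oplus\eta^\perp$ orthogonally. If $-R\eta\le A\le R\eta$ with $R\ge1$, and $A|_H\in\cQ(\omega|_H)$, then $A+2s\eta+K\eta^\perp\in\cQ(\omega)$ for $K\ge CR^2s^{-3}$.
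\end{enumerate}
\end{lem}

\begin{proof}
If $F_\omega(A)\le c$, then all $\mu_i\le\mu_*$. Replacing $A$ by $A\pm s\omega$ replaces $\mu_i$ by $\mu_i/(1\pm s\mu_i)$. This gives \ref{a2}. Since either $F_\omega(A)\le c/2$ or $\mu_p\ge1/C$, it also gives $F_\omega(A+s\eta)\le F_\omega(A+s\omega)\le c-s/C$. As $A+s\eta\ge s\eta$, passing from $\omega$ to $\omega'$ raises each eigenvalue by at most $\kappa s$. This proves \ref{a1} for small $\kappa$.

For the form in \ref{a3} we have $P\le c-\kappa s$ and $\mu_1\le\kappa^2s$. Hence $Q=P+g(\mu_1)\le c$ if $\kappa\sup g'\le1$. In \ref{a4}, the min-max principle shows that the $j$-th largest eigenvalue does not increase, for each $j$.

For \ref{a5}, put $\tau=\kappa s^2$. The Cauchy-Schwarz inequality gives
\[
A+2s\eta+K\eta^\perp\ge(A+s\eta)|_H\oplus\tfrac K2\eta^\perp,\qquad\omega\le(\omega+\tau\eta)|_H\oplus\tfrac2\tau\eta^\perp .
\]
By \ref{a1}, the value of $Q$ is at most $c-\kappa s+C/(\tau K)\le c$.
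\end{proof}

We fix a regularized maximum $\rmax$. It is smooth, convex and nondecreasing, commutes with adding constants, satisfies $\max\le\rmax\le\max+1$, and equals $\max$ when its two arguments differ by at least $1$. At each point $\ddc\rmax(u,v)$ dominates a convex combination of $\ddc u$ and $\ddc v$. Hence $\rmax$ preserves the conditions defined by $\cP$ and $\cQ$.

Let $(M,\eta)$ be a compact K\"ahler manifold with a smooth form $0\le\omega\le\eta$, and let $\cK$ be $\cP$ or $\cQ$. We say that a current lies \emph{weakly in} $\cK(\omega)$ if it dominates a weak limit of continuous forms in $\cK(\omega)$. These forms need not be closed. The next lemma is a quantitative version of the gluing in \cite{Dem,BK}, which was applied to the $J$-equation in \cite{GChen}.

\begin{lem}\label{lemreg}
Let $\vartheta$ be a smooth real $(1,1)$-form on $M$. There are $C$ and $L_0$, depending only on $M,\eta,\omega,g,c$ and a bound for $\|\vartheta\|_{C^1}$, with the following property. Let $u\le0$ be quasi-psh, with $\vartheta+\ddc u$ weakly in $\cK(\omega)$. Let $L\ge L_0$ and $1/L\le\lambda\le1$, and put $S(x)=\sup_{B(x,e^{-L})}u$. Then there is $\tilde u\in C^\infty(M)$ such that
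\begin{enumerate}[label={\upshape(\roman*)}]
\item $2S-1\le\tilde u\le0$;
\item $\vartheta+C\lambda\eta+\ddc\tilde u\in\cK(\omega)$ on $\{S\ge-\lambda L\}$;
\item $\|\tilde u\|_{C^3}\le e^{CL}$, provided that $u\ge-\lambda L$ on $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $r=e^{-L}$ and $\nu=(1-S)/L$. Fix a finite atlas and smooth functions $\zeta_i$, compactly supported in the charts, with $\sum\zeta_i^2=1$. Let $u_i\le0$ be the convolution of $u$ in the $i$-th chart with a standard kernel of radius $r$. We claim that
\begin{equation}\label{eqcompare}
|u_i-S|\le C\nu\quad\text{on }\operatorname{supp}\zeta_i .
\end{equation}
Fix $x\in\operatorname{supp}\zeta_i$ and translate the coordinates so that $x=0$. For a uniform $K$, the function $v=u+K|z|^2$ is psh. Thus $h(t)=\max_{|z|\le t}v$ is convex and nondecreasing in $\log t$, and $h(t_0)\le C$ for a fixed $t_0>0$. Choose a uniform $D\ge2$ such that $B(x,r)$ lies between the Euclidean balls of radii $r/D$ and $Dr$. Then $h(r/D)-Kr^2\le S(x)\le h(Dr)$, and convexity gives
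\[
h(Dr)-h(r/D)\le2\log D\,\frac{h(t_0)-h(Dr)}{\log(t_0/Dr)}\le C\nu(x).
\]
Take $|y|\le r/2$ with $v(y)=h(r/2)$. The submean inequality on $\{|z-y|<3r/2\}$ shows that the mean of $h(2r)-v\ge0$ over $\{|z|<r\}$ is at most $C(h(2r)-h(r/2))\le C\nu(x)$. This proves \eqref{eqcompare}.

The coefficients of $\vartheta$, $\omega$ and $\eta$ vary by $O(r)$ on a ball of radius $r$. Apply Lemma \ref{lemalg}\ref{a1} with $s=C\sqrt r$ to the approximating forms, average using \ref{G2}, and pass to the limit. We obtain
\[
\vartheta+C\sqrt r\,\eta+\ddc u_i\in\cK(\omega)\quad\text{on }\operatorname{supp}\zeta_i .
\]
Now set $\tilde u=\lambda\log\sum_i\zeta_i^2e^{u_i/\lambda}$. Then (i) follows from \eqref{eqcompare} when $L_0$ is large. Put $w_i=\zeta_i^2e^{(u_i-\tilde u)/\lambda}$, so that $\sum w_i=1$. Since $\zeta_i^2\ddc\log\zeta_i^2\ge-C\eta$, at every point $x$ we have
\[
\ddc\tilde u\ge\sum_iw_i\,\ddc u_i-C\lambda\sum_{i:\,x\in\operatorname{supp}\zeta_i}e^{(u_i-\tilde u)/\lambda}\,\eta .
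\]
Where $S\ge-\lambda L$ we have $\nu\le2\lambda$, so the exponentials are bounded by \eqref{eqcompare}. Since $\sqrt r\le\lambda$, this gives (ii). In case (iii) the exponentials are bounded everywhere, and $\|u_i\|_{C^3}\le CLr^{-3}$. Differentiating $\tilde u$ gives the stated bound.
\end{proof}

\subsection{Barriers on subvarieties}\label{secbarrier}
In this subsection $M$ is a compact connected K\"ahler manifold of dimension $p\ge2$.

\begin{lem}\label{lemtwist}
There is $a>0$, depending only on $p,g,c$, with the following property. Let $\omega$ and $A_0$ be K\"ahler forms on $M$ with $A_0\in\cQ(\omega)$. Let $h>0$ be smooth, with $\int h\,\omega^p=\int\omega^p$. Then some K\"ahler form $A\in[A_0]$ satisfies
\[
c-P_\omega(A)\ge a\,h\,\omega^p/A^p .
\]
\end{lem}

\begin{proof}
We use \cite[Theorem 1.11]{GChen}. Suppose that $P_\omega(A_0)<c$, and that $f>-c^{1-p}/(2p)$ is smooth with $\int f\omega^p=\int(cA_0^p-p\,\omega\wedge A_0^{p-1})\ge0$. The theorem gives a K\"ahler form $A\in[A_0]$ with $P_\omega(A)<c$ and $Q_\omega(A)+f\omega^p/A^p=c$.

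Take $a=c^{1-p}/(2p)$ and $f=f_0+a(h-1)$, where the constant $f_0\ge0$ is fixed by the integral condition. Since $\omega^p/A^p=\prod\mu_i\le c^{p-1}\mu_1$, we get
\[
c-P_\omega(A)=\mu_1+f\,\omega^p/A^p\ge(c^{1-p}+f)\,\omega^p/A^p\ge ah\,\omega^p/A^p.\qedhere
\]
\end{proof}

\begin{lem}\label{lemdual}
There is $a'>0$, depending only on $p,g,c$, such that the following holds for $\omega,A_0$ as in Lemma \ref{lemtwist}. If $\beta\le a'\int\omega^p/\int A_0^p$, there is a quasi-psh $\psi$ such that $A_0-\beta\omega+\ddc\psi$ lies weakly in $\cP(\omega)$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the set of $e\in C^0(M)$ such that $A-e\omega\in\cP(\omega)$ for some K\"ahler form $A\in[A_0]$. This set is convex, and it is stable under subtracting nonnegative continuous functions.

Let $h$ and $A$ be as in Lemma \ref{lemtwist}. By Lemma \ref{lemalg}\ref{a2}, the function $e=\kappa(c-P_\omega(A))/(1+c)$ belongs to $\mathcal C$, and $0\le e\le1$. With $a'=\kappa a/(1+c)$, the Cauchy-Schwarz inequality gives
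\begin{equation}\label{eqCS}
\int eh\,\omega^p\ge a'\int h^2\frac{\omega^p}{A^p}\,\omega^p\ge a'\frac{(\int h\,\omega^p)^2}{\int A_0^p}\ge\beta\int h\,\omega^p .
\end{equation}

It follows that the constant $\beta$ lies in the $L^2$-closure of $\mathcal C$. Otherwise, the Hahn-Banach theorem gives $h\in L^2$ with $\sup_{e\in\mathcal C}\int(e-\beta)h\,\omega^p<0$. Necessarily $h\ge0$ and $h\neq0$. We may normalize $h$ and approximate it in $L^2$ by smooth positive functions. Since the functions $e$ in \eqref{eqCS} are uniformly bounded, we reach a contradiction.

Take $e_j\in\mathcal C$ converging to $\beta$ in $L^2$, with corresponding K\"ahler forms $A_0+\ddc\psi_j$ and $\max\psi_j=0$. Any $L^1$-limit $\psi$ of a subsequence has the required property.
\end{proof}

Now suppose that we are given a holomorphic map $\pi\colon M\to X$ that is an immersion at a general point. We write $\chi$ and $\omega$ also for their pullbacks, and fix a K\"ahler form $\eta\ge\omega$ on $M$. By \ref{G3} and Lemma \ref{lemalg}\ref{a4},\ref{a1}, for every $\varepsilon>0$ there is $v\in C^\infty(M)$ with
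\begin{equation}\label{eqpull}
\chi+\varepsilon\eta+\ddc v>0,\qquad Q_\omega(\chi+\varepsilon\eta+\ddc v)<c .
\end{equation}
This also holds when $\dim M=1$.

\begin{prop}\label{propbarrier}
There are constants $b\in(0,1]$, $D\ge4$ and $C$, a quasi-psh function $\psi\le0$, and a quasi-psh function $\rho<0$ with analytic singularities, such that the following holds. For every sufficiently large $N$ there is a continuous function $\Psi_N\colon M\to[-\infty,0)$, smooth outside $\{\rho=-\infty\}$, with
\begin{gather*}
\max\{D\rho-N/4,\ 3\psi-C\}\le\Psi_N\le\rho,\\
\chi-b\eta+\ddc\Psi_N\in\cP(\omega)\quad\text{on }\{\rho\ge-N\}.
\end{gather*}
\end{prop}

\begin{proof}
Put $\beta=a'\int\omega^p/\int(\chi+\eta)^p>0$. The class $[\omega]$ is nef with positive volume, so by \cite[Theorem 0.5]{DP} there is a quasi-psh $\psi_0$ with $\beta\omega+\ddc\psi_0\ge4b\eta$ for some $b\in(0,1]$. Let $A_0$ be the form in \eqref{eqpull} for $\varepsilon=b$. Then $A_0\in\cQ(\omega+\tau\eta)$ for small $\tau>0$. Lemma \ref{lemdual}, applied with the K\"ahler form $\omega+\tau\eta$, gives $\psi_1$ such that $\chi+b\eta-\beta\omega+\ddc\psi_1$ lies weakly in $\cP(\omega)$. Let $\psi\le0$ be $\psi_0+\psi_1$ minus a constant. Then
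\[
\chi-3b\eta+\ddc\psi\ \text{ lies weakly in }\cP(\omega).
\]

Write $S_L(x)=\sup_{B(x,e^{-L})}\psi$. Fix $\lambda\in(0,1]$ so small that Lemma \ref{lemreg} gives, for all large $L$, smooth functions $\tilde\psi_L$ with
\[
2S_L-1\le\tilde\psi_L\le0,\qquad\chi-2b\eta+\ddc\tilde\psi_L\in\cP(\omega)\ \text{ on }\{S_L\ge-\lambda L\}.
\]
Fix $s\in(0,1]$ with $s(\chi+\eta)\le b\eta$, and put $\gamma=s\lambda/16$.

We have $\ddc\psi\ge-\chi$. Demailly's approximation \cite[Propositions 3.1 and 3.7]{Dem} gives functions $\psi^{(k)}\ge\psi$ with analytic singularities, smooth outside their poles, such that for large $k$ and small $r$,
\[
\ddc\psi^{(k)}\ge-\chi-\eta,\qquad\psi^{(k)}(x)\le\sup_{B(x,r)}\psi+\frac Ck|\log r|+C_k .
\]
Take $k$ with $C/k\le\gamma$ and subtract a constant. We obtain a function $\sigma$ with
\[
\psi-C\le\sigma\le\min\{-1,\ S_L+\gamma L\}\quad\text{for all large }L .
\]

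Set $\rho=s\sigma$, $D=4/s$, $N=s\lambda L/2$ and $\Psi_N=\tilde\psi_L+\rho$. Then $3\psi-C\le\Psi_N\le\rho$, and
\[
\Psi_N\ge2S_L-1+\sigma\ge4\sigma-2\gamma L=D\rho-N/4 .
\]
On $\{\rho\ge-N\}$ we have $S_L\ge-\lambda L/2-\gamma L\ge-\lambda L$. Since $\ddc\rho\ge-b\eta$, the cone condition follows.
\end{proof}

The next lemma passes from $\cP$ to $\cQ$ at a logarithmic cost. The use of an auxiliary Monge-Amp\`ere equation is in the spirit of \cite{GPT,FLZZ}.

\begin{lem}\label{lemPQ}
Let $\varepsilon,\delta\in(0,1]$, and let $v\in C^\infty(M)$ satisfy \eqref{eqpull} and $\max v=0$. There is a smooth $w$ with $-C\ell(\delta)\le w\le0$, where $C$ is independent of $v$, that has the following property. Let $u\colon M\to[-\infty,0]$ be continuous. Suppose that near $\{u+w\ge v-1\}$ it is smooth and satisfies
\[
\chi+(\varepsilon-2\delta)\eta+\ddc u\in\cP(\omega).
\]
Then $q=\rmax(v,u+w)$ is smooth, $u+w\le q\le1$, and $\chi+\varepsilon\eta+\ddc q\in\cQ(\omega)$.
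\end{lem}

\begin{proof}
Put $K=(\kappa\delta)^{-2p}$. Since $v$ is $(\chi+\eta)$-psh, uniform exponential integrability \cite{Tian} gives $T=C\ell(\delta)$ such that $\{v<1-T\}$ has volume at most $(2K^2)^{-1}\int\eta^p$. Let $0\le\zeta\le1$ be a smooth function supported in this set and equal to $1$ on $\{v\le-T\}$. Let $f=f_0+K\zeta$, where the constant $f_0\in[1/2,1]$ is chosen so that $\int f\eta^p=\int\eta^p$. Then $\|f\|_{L^2}\le C$. By Yau's theorem and Ko{\l}odziej's estimate \cite{Yau,Kol}, there is a smooth $\eta$-psh function $w_0$ with
\[
(\eta+\ddc w_0)^p=f\eta^p,\qquad-C\le w_0\le0 .
\]
Set $w=\delta w_0-T-1$. At a point where $u+w\ge v-1$ we have $v\le-T$, so $f\ge K$. There Lemma \ref{lemalg}\ref{a3}, with $s=\delta$ and $B=\delta(\eta+\ddc w_0)$, gives $\chi+\varepsilon\eta+\ddc(u+w)\in\cQ(\omega)$. Near all other points $q=v$.
\end{proof}

\subsection{The induction on subvarieties}\label{secind}
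For $Y\subset X$, let $d_Y$ be the $\omega$-distance to $Y$.

\begin{prop}\label{propind}
Let $Y\subset X$ be a nonempty closed analytic subset of dimension at most $p$. There is a constant $C$ with the following property. For every $\delta\in(0,1]$, with $m=C\ell(\delta)^{\max\{p-1,0\}}$, there is a smooth function $U$ on $\{d_Y<e^{-m/\delta}\}$ such that
\[
|U|\le m,\qquad\chi+\delta\omega+\ddc U\in\cQ(\omega).
\]
\end{prop}

For $p=0$, take $U=K|z|^2$ near each point of $Y$, with $K$ large and fixed. The main part of the inductive step is the following lemma.

\begin{lem}\label{lemscales}
Let $\pi\colon M\to X$ be as in Subsection \ref{secbarrier}, with $p=\dim M\ge2$. Assume Proposition \ref{propind} in dimension at most $p-1$. Then for every $\delta\in(0,1]$ there is $u\in C^\infty(M)$ with
\[
-C\ell(\delta)^{p-1}\le u\le0,\qquad\chi+\delta\eta+\ddc u\in\cP(\omega).
\]
\end{lem}

\begin{proof}
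We use the notation of Proposition \ref{propbarrier}. If $\rho$ has no poles, a single $\Psi_N$ works for all $\delta$. Otherwise $W=\pi(\{\rho=-\infty\})$ is analytic of dimension at most $p-1$. The {\L}ojasiewicz inequality gives $d_W\circ\pi\le Ce^{\rho/C}$. For $j\ge0$ put
\[
\delta_j=b\,(8D)^{-j},\qquad m_j=C_0(j+1)^{p-2},\qquad N_j=8Dm_j/\delta_j .
\]
Apply Proposition \ref{propind} to $W$ and $\delta_j/2$, and pull back using Lemma \ref{lemalg}\ref{a4}. If $C_0\ge1$ is large, we get smooth functions $U_j$ near $\{\rho\le-m_j/\delta_j\}$ with
\[
|U_j|\le m_j,\qquad\chi+\delta_j\eta+\ddc U_j\in\cP(\omega).
\]
We also take $C_0$ so large that $\Psi_N$ exists for all $N\ge N_0$.

We construct smooth functions $u_j\le0$ on $M$ such that
\begin{equation}\label{eqinv}
\chi+\delta_j\eta+\ddc u_j\in\cP(\omega),\qquad\osc_{\{\rho\le-N_j\}}u_j\le2m_j,
\end{equation}
and $\min u_{j+1}\ge\min u_j-Cm_{j+1}$. This proves the lemma, since then $\min u_j\ge-C(j+1)^{p-1}$, and $\delta_j\le\delta$ for some $j\le C\ell(\delta)$. The function $u_0$ is given by \eqref{eqpull}, after enlarging $C_0$.

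Suppose that $u_j$ is given. Write
\[
m=m_{j+1},\qquad N=N_{j+1},\qquad N'=\frac N{8D}=\frac m{\delta_{j+1}}\ge N_j,\qquad\tau=\frac{\delta_j}b\le1 .
\]
Then $\tau N'=8Dm/b$ and $\tau N=64D^2m/b$. Set
\begin{gather*}
a=(1-\tau)\max_{\{\rho\le-N_j\}}u_j,\\
v=(1-\tau)u_j+\tau\Psi_N,\qquad w=U_{j+1}+a-\tfrac34\tau N .
\end{gather*}
The function $w$ is defined near $\{\rho\le-N'\}$. Since $(1-\tau)\delta_j-\tau b\le0$, convexity gives $\chi+\ddc v\in\cP(\omega)$ on $\{\rho\ge-N\}$. We have $\Psi_N\ge-N/2$ on $\{\rho\ge-2N'\}$, and $\Psi_N\le-N$ on $\{\rho\le-N\}$. Therefore
\begin{align*}
v&\ge a-2m-\tfrac12\tau N>w+1&&\text{on }\{-2N'\le\rho\le-N'\},\\
v&\le a-\tau N<w-1&&\text{on }\{\rho\le-N\}.
\end{align*}
Define $u_{j+1}=v$ on $\{\rho>-2N'\}$, and $u_{j+1}=\rmax(v,w)$ on $\{\rho<-N'\}$. The two definitions agree on the overlap, and $u_{j+1}=w$ near $\{\rho\le-N\}$. Thus $u_{j+1}$ is smooth and satisfies \eqref{eqinv}. It is nonpositive, because $v\le0$ on $M$ and $v,w\le-1$ on $\{\rho<-N'\}$.

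Finally, $v\ge\min u_j-\tau N/2$ on $\{\rho>-2N'\}$, and $w\ge\min u_j-\tau N$. Hence $\min u_{j+1}\ge\min u_j-64D^2m/b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propind}]
Let $\dim Y=p\ge1$, and assume the statement in lower dimensions. It suffices to obtain the cone condition with $C\delta$ in place of $\delta$. Below, $m$ denotes a sufficiently large fixed multiple of $\ell(\delta)^{p-1}$.

Let $W\subset Y$ be a nonempty analytic set of dimension less than $p$ that contains the singular locus of $Y$ and its components of dimension less than $p$. By embedded resolution \cite{BM}, there is a composition $\pi\colon\tilde X\to X$ of blow-ups with smooth centres over $W$ such that the closure $M$ of $\pi^{-1}(Y\setminus W)$ is smooth. If $Y=X$, we take $M=\tilde X=X$. We omit $\pi^*$ from the notation, and fix a K\"ahler form $\eta\ge\omega$ on $\tilde X$.

\emph{A subsolution on $M$.} We claim that there is $q\in C^\infty(M)$ with
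\begin{equation}\label{eqonM}
-m\le q\le0,\qquad\chi+3\delta\eta+\ddc q\in\cQ(\omega)\quad\text{on }M .
\end{equation}
We may work on one component of $M$. If $p=1$, letting $\varepsilon\to0$ in \eqref{eqpull} gives $\int\chi\ge\int\omega/\mu_*$. Solving a Poisson equation, we find a fixed $q$ with $\chi+\ddc q\ge\omega/\mu_*$, which suffices. If $p\ge2$, apply Lemma \ref{lemPQ}, with $\varepsilon=3\delta$, to the function $u$ of Lemma \ref{lemscales}, and subtract $1$. This proves \eqref{eqonM}, and finishes the proof when $Y=X$. From now on let $p<n$.

\emph{Extension to a tube.} Apply Lemma \ref{lemreg} with $\lambda=\delta$ and $L=m/\delta$. We get $\tilde q$ with
\[
|\tilde q|\le3m,\qquad\|\tilde q\|_{C^3}\le e^{Cm/\delta},\qquad\chi+C\delta\eta+\ddc\tilde q\in\cQ(\omega)\quad\text{on }M .
\]
On a fixed tubular neighbourhood of $M$, let $\Pi$ be the nearest point projection and $d$ the $\eta$-distance to $M$. Put $\tilde U=\tilde q\circ\Pi+Kd^2$. At points of $M$, the form $\ddc d^2$ is a fixed positive multiple of the normal part $\eta^\perp$. By Lemma \ref{lemalg}\ref{a5}, we can take $K=e^{Cm/\delta}$ so that the ambient form $\chi+C\delta\eta+\ddc\tilde U$ lies in $\cQ(\omega)$ at all points of $M$.

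In a fixed atlas, the coefficients of this form have Lipschitz constant at most $e^{Cm/\delta}$, and those of $\omega$ and $\eta$ are uniformly Lipschitz. Compare a point $x$ with $\Pi(x)$ and use Lemma \ref{lemalg}\ref{a1} with $s=\delta$. We find $C_1\ge1$ such that
\[
|\tilde U|\le C_1m,\qquad\chi+C_1\delta\eta+\ddc\tilde U\in\cQ(\omega)\quad\text{on }\Omega=\{d<e^{-C_1m/\delta}\}.
\]

\emph{Descent to $X$.} Identify $\tilde X\setminus\pi^{-1}(W)$ with $X\setminus W$. On this set $\eta\le Cd_W^{-C}\omega$, by the {\L}ojasiewicz inequality for the Jacobian of $\pi$. There is also a smooth function $\sigma$ on $X\setminus W$ with
\[
C\omega+\ddc\sigma\ge\eta,\qquad-C(1+|\log d_W|)\le\sigma\le C+\log d_W .
\]
Indeed, $[\omega]-\epsilon[E]$ is K\"ahler on $\tilde X$ for some effective exceptional divisor $E$ and some $\epsilon>0$. We take a multiple of $\log|s_E|^2$ for a suitable metric, and add a quasi-psh function with logarithmic poles along the ideal of $W$ \cite[Lemma 2.1]{DP}.

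The function $V=\tilde U+C_1\delta\sigma$ satisfies $\chi+C\delta\omega+\ddc V\in\cQ(\omega)$ on $\Omega\setminus\pi^{-1}(W)$. Put $r_0=e^{-m/\delta}$. For some constant $C_2$,
\[
V\ge-C_2m\ \text{ where }d_W\ge r_0/2,\qquad V\le C_2m+\delta\log d_W\ \text{ where }d_W\le1 .
\]

\emph{Gluing near $W$.} The inductive hypothesis gives a function $U_W$ on $\{d_W<r_0\}$ with $|U_W|\le m$ and $\chi+\delta\omega+\ddc U_W\in\cQ(\omega)$. Put
\[
U'=U_W-(C_2+3)m,\qquad r_1=e^{-(2C_2+6)m/\delta}.
\]
Wherever both functions are defined, $U'<V-1$ if $d_W\ge r_0/2$, and $U'>V+1$ if $d_W\le r_1$.

Let $r_2=e^{-C_3m/\delta}<r_1/4$. Suppose that $d_Y(x)<r_2$ and $d_W(x)>r_1/2$. A shortest path from $x$ to $Y$ stays in $\{d_W>r_1/4\}$. Its lift ends on $M$ and has $\eta$-length at most $Cr_1^{-C}r_2$. Hence $x\in\Omega$ if $C_3$ is large. On $\{d_Y<r_2\}$ we may therefore define
\[
U=\begin{cases}
U'&\text{if }d_W<r_1,\\
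\rmax(U',V)&\text{if }r_1/2<d_W<r_0,\\
V&\text{if }d_W>r_0/2 .
\end{cases}
\]
This function is smooth, $|U|\le Cm$, and $\chi+C\delta\omega+\ddc U\in\cQ(\omega)$.
\end{proof}

Proposition \ref{propind} for $Y=X$ and $\delta=\kappa\varepsilon$, followed by Lemma \ref{lemalg}\ref{a2}, gives $u_\varepsilon\in\cH$ with
\begin{equation}\label{eqkey}
Q_\omega(\chi_{u_\varepsilon})\le c+\varepsilon,\qquad\|u_\varepsilon\|_\infty\le C\ell(\varepsilon)^{n-1}.
\end{equation}
This proves Theorem \ref{thmkey}. We also need a lower bound that is independent of $\varepsilon$.

\begin{prop}\label{propuniform}
There are $\delta_*>0$ and a quasi-psh function $\psi\le0$ on $X$ such that for all $\varepsilon\in(0,1]$ and $\delta\in(0,\delta_*]$, some $q\in\cH$ satisfies
\[
Q_\omega(\chi_q)\le c+\varepsilon,\qquad C\delta\psi-C\ell(\delta)^{n-1}\le q\le1 .
\]
\end{prop}

\begin{proof}
Take $M=X$ and $\eta=\omega$ in Proposition \ref{propbarrier}, and put $\delta_*=b/3$ and $\tau=3\delta/b$. Let $u'$ be given by Lemma \ref{lemscales}, and set $u=(1-\tau)u'+\tau\Psi_N$. Then $\chi-2\delta\omega+\ddc u\in\cP(\omega)$ on $\{\rho\ge-N\}$, and
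\[
\tau(3\psi-C)-C\ell(\delta)^{n-1}\le u\le\tau\rho .
\]
Let $v$ and $w$ be as in Lemma \ref{lemPQ}, with $\kappa\varepsilon$ in place of $\varepsilon$. For large $N$, the set $\{u+w\ge v-1\}$ is contained in $\{\rho>-N\}$. Lemma \ref{lemPQ} and Lemma \ref{lemalg}\ref{a2} now give $q$.
\end{proof}

\subsection{The flow and the lower bound of the \texorpdfstring{$\mathcal J$}{J}-functional}\label{secflow}
Write $F(\varphi)=\Lambda_{\chi_\varphi}\omega$ and $V=\int_X\chi^n$. The function $1/F$ is positive and concave in $\varphi$. In particular $F$ is convex.

\begin{lem}\label{lemflow}
If the pair is $J$-nef, every $J$-flow satisfies $\|\varphi_t\|_\infty\le C(\log t)^{n-1}$ and \eqref{eqtrace} for $t\ge3$.
\end{lem}

\begin{proof}
If $F(u)\le c+\varepsilon$, then $u-\varepsilon t$ is a subsolution of the flow. The comparison principle gives
\begin{equation}\label{eqcomp}
\varphi_t\ge u-\varepsilon t-\max(u-\varphi_0).
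\end{equation}
Taking $\varepsilon=1/t$ and $u=u_\varepsilon$ from \eqref{eqkey}, we get $\varphi_t\ge-C(\log t)^{n-1}$.

The energy $E(\varphi)=\frac1{n+1}\sum_{i=0}^n\int\varphi\,\chi_\varphi^i\wedge\chi^{n-i}$ is constant along the flow. For $f=\varphi_t-\min\varphi_t\ge0$ we obtain
\[
E(\varphi_0)-V\min\varphi_t=E(f)\ge\frac1{n+1}\int f\chi^n\ge\frac V{n+1}\max f-C .
\]
This proves the first assertion.

Let $\mathcal L$ be the linearization of $-F$ at $\varphi_t$, and write $F_t=F(\varphi_t)$ and $c'=c+\varepsilon$. Then $(\partial_t-\mathcal L)F_t=0$, so $(\partial_t-\mathcal L)(F_t-c')^2\le0$. The concavity of $1/F$ gives
\[
\mathcal L(u_\varepsilon-\varphi_t)\ge F_t^2\left(\frac1{c'}-\frac1{F_t}\right).
\]
Therefore
\[
(\partial_t-\mathcal L)(u_\varepsilon-\varphi_t-\varepsilon t)\le F_t-c'-\frac{F_t(F_t-c')}{c'}=-\frac{(F_t-c')^2}{c'} .
\]
Thus $t(F_t-c')^2/c'+u_\varepsilon-\varphi_t-\varepsilon t$ is a subsolution of $\partial_t-\mathcal L$, and it is at most $\max(u_\varepsilon-\varphi_0)$ for all time. At a given time $t$, the choice $\varepsilon=1/t$ yields \eqref{eqtrace}.
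\end{proof}

\begin{lem}\label{lemlip}
Let $\varepsilon\in(0,1]$, and let $u,v\in\cH$ satisfy $F(u),F(v)\le c+\varepsilon$. Then
\[
|\cJ(u)-\cJ(v)|\le2V\varepsilon\|u-v\|_\infty,\qquad\|d(u-v)\|_{L^1(\omega)}^2\le C\varepsilon\|u-v\|_\infty .
\]
\end{lem}

\begin{proof}
Put $w=v-u$ and $A_s=\chi_u+s\,\ddc w$ for $s\in[0,1]$. By convexity, $\Lambda_{A_s}\omega\le c'=c+\varepsilon$. Since $\int(\Lambda_{A_s}\omega-c)A_s^n=0$, we have $\int|\Lambda_{A_s}\omega-c|A_s^n\le2V\varepsilon$. Integrating $d\cJ$ along the segment gives the first inequality.

The measures $\nu_s=c'A_s^n-n\,\omega\wedge A_s^{n-1}$ are nonnegative and have mass $V\varepsilon$. Integration by parts gives
\[
2V\varepsilon\|w\|_\infty\ge\int w\,(\nu_0-\nu_1)=\int_0^1\!\!\int\sqrt{-1}\partial w\wedge\bar\partial w\wedge\Theta_s\,ds,
\]
where $\Theta_s=n(c'A_s^{n-1}-(n-1)\omega\wedge A_s^{n-2})$. In an $A_s$-orthonormal frame that diagonalizes $\omega$, the integrand is
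\[
\sum_i\Big(c'-\sum_{j\ne i}\mu_j\Big)|w_i|^2A_s^n\ge\sum_i\mu_i|w_i|^2A_s^n\ge\mu_1^2|\partial w|_\omega^2A_s^n\ge\frac{|\partial w|^2_\omega}{C\Lambda_\omega A_s}\,\omega^n .
\]
In the last step we used $A_s^n\ge\omega^n/(C\mu_1)$ and $1/\mu_1\le\Lambda_\omega A_s$. The integral $\int(\Lambda_\omega A_s)\,\omega^n$ is cohomological, so the Cauchy-Schwarz inequality completes the proof.
\end{proof}

\begin{prop}\label{proplower}
If the pair is $J$-nef, then $\inf_\cH\cJ>-\infty$, and $\cJ(\varphi_t)\to\inf_\cH\cJ$ along every $J$-flow.
\end{prop}

\begin{proof}
Let $v_j=u_{2^{-j}}$. By \eqref{eqkey} and Lemma \ref{lemlip}, $|\cJ(v_{j+1})-\cJ(v_j)|\le C2^{-j}j^{n-1}$ for $j\ge1$. Hence $\cJ(v_j)$ converges to a finite number $\cJ_*$.

Consider the flow from any $\varphi_0\in\cH$, and put $t_j=8^j$. By Lemma \ref{lemflow}, for large $j$ we have $F(\varphi_{t_j})\le c+2^{-j}$ and $\|\varphi_{t_j}\|_\infty\le Cj^{n-1}$. Lemma \ref{lemlip} gives $\cJ(\varphi_{t_j})-\cJ(v_j)\to0$. Since $\cJ$ decreases along the flow, $\cJ(\varphi_0)\ge\lim\cJ(\varphi_t)=\cJ_*$. The number $\cJ_*$ does not depend on $\varphi_0$, so it equals $\inf_\cH\cJ$.
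\end{proof}

\begin{proof}[Proof of Theorem \ref{thmflow}]
Apply \eqref{eqcomp} to the function $q$ of Proposition \ref{propuniform}, and let $\varepsilon\to0$. We get $\varphi_t\ge C\delta\psi-C\ell(\delta)^{n-1}$ for all $t$ and all $\delta\le\delta_*$. We may subtract a constant so that $\psi\le-3$. Choosing $\delta=\delta_*/|\psi(x)|$ at each point $x$ where $\psi$ is finite gives
\[
\varphi_t\ge-C(\log(-\psi))^{n-1}.
\]
Together with Lemma \ref{lemflow}, this is the lower bound in \eqref{eqC0}.

Choose $a>0$ such that $a\psi$ is $\chi$-psh. For $0<\gamma\le1/2$, put $h_\gamma=-(1-a\psi)^\gamma$. Then $\chi+\ddc h_\gamma\ge\chi/2$ and $\varphi_t\ge h_\gamma-C_\gamma$. The set $\{\psi<-s\}$ has Monge-Amp\`ere capacity $O(1/s)$, so $\{h_\gamma<-s\}$ has capacity $O(s^{-1/\gamma})$. By \cite[Lemma 5.1]{GZ}, $h_\gamma\in\cE^q$ when $1/\gamma>n+q$. Fix such a $\gamma$ for $q=1$, and put $h=h_\gamma-C_\gamma\le\varphi_t$. Then
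\[
E(\varphi_0)-E(h)=E(\varphi_t)-E(h)\ge\frac1{n+1}\int(\varphi_t-h)\chi_h^n\ge\frac{2^{-n}}{n+1}\int(\varphi_t-h)\chi^n .
\]
Hence $\max\varphi_t\le C$, which completes \eqref{eqC0}.

By Lemmas \ref{lemflow} and \ref{lemlip}, $\|d(\varphi_s-\varphi_t)\|_{L^1}\le Ct^{-1/5}$ for $t\le s\le2t$. Let $f_t$ be $\varphi_t$ minus its mean value. Summing over dyadic intervals and using the Poincar\'e inequality, we see that $f_t$ converges in $W^{1,1}$ to a $\chi$-psh function $\varphi_\infty$ that satisfies \eqref{eqrate}. Since $\varphi_\infty\ge h_\gamma-C_\gamma$ for every $\gamma$, it belongs to every $\cE^q$.

It remains to show that $\varphi_\infty$ is a minimizer. For large integers $j\le k$, any regularized maximum $f$ of $f_j,\dots,f_k$ with small smoothing parameter satisfies $F(f)\le c+j^{-1/3}$ and $f_j\le f\le C$. By Lemma \ref{lemlip},
\[
|\cJ(f)-\cJ(f_j)|\le Cj^{-1/3}(\log j)^{n-1}.
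\]
The functional $\cJ$ is continuous under uniform and monotone limits. So the same bound holds for $\hat f_j=(\sup_{i\ge j}f_i)^*$ in place of $f$. As $\hat f_j$ decreases to $\varphi_\infty$, Proposition \ref{proplower} gives $\cJ(\varphi_\infty)=\inf_\cH\cJ$. Every element of $\cE^1$ is a decreasing limit of elements of $\cH$ \cite{BK}, so this is also the infimum over $\cE^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We have shown that (a) implies (c) and (d). Clearly (c) implies (b), and (d) implies (e).

To deduce (a), it suffices to find, for every $\varepsilon>0$, some $u\in\cH$ with $F(u)\le c+\varepsilon$. Indeed, $(c+\varepsilon)\chi_u^p-p\,\omega\wedge\chi_u^{p-1}$ is then nonnegative on every $p$-dimensional subvariety. If (b) holds, then $\cJ_{\omega+\varepsilon\chi}=\cJ_\omega+\varepsilon\cJ_\chi$ is coercive. By \cite[Theorem 1.1]{GChen} it has a critical point $u$, and $F(u)\le c+n\varepsilon$. If (e) holds, take the time average $u=\frac1t\int_0^t\varphi_s\,ds$. By convexity, $F(u)\le c-(\varphi_t-\varphi_0)/t$.
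\end{proof}

\subsection{An example with logarithmic growth}\label{secexample}
Let $[x_0:x_1:x_2]$ be coordinates on $\mathbb P^2$, with indices modulo $3$, and put $F_i=x_{i+1}^4-4x_{i+2}^4$. Let $X$ be the blow-up of the twelve points $\bigcup_i\{x_i=F_i=0\}$. Let $H$ be the pullback of a line, $E$ the total exceptional divisor, and $\Gamma_i$ the strict transform of $\{x_i=0\}$. The line bundle
\[
L=4H-E=H+\Gamma_0+\Gamma_1+\Gamma_2
\]
has $L\cdot\Gamma_i=0$ and $L^2=4$, so it is nef and big. Its restriction to the triangle $\bigcup\Gamma_i$ is flat but not unitary. That such monodromy on a cycle of rational curves obstructs semipositivity is known from the work of Koike \cite{Koi}. We need a quantitative statement.

Choose a K\"ahler form $\omega$ with $[\omega]^2=(\pi c_1(L))^2$, and a K\"ahler form $\chi\in[\omega]+\pi c_1(L)$. Then $c=1$, and the pair is $J$-nef because $L$ is nef. Put $\xi=\chi-\omega$. Give $L$ a metric such that $\xi=-\ddc\log|s|$ for local holomorphic frames $s$.

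\begin{lem}\label{lemexample}
Every $\xi$-psh function is unbounded. If $\varepsilon>0$ is small and $v$ is smooth with $\xi+\varepsilon\omega+\ddc v\ge0$, then $\osc v\ge\log_5(1/\varepsilon)-C$.
\end{lem}

\begin{proof}
The quartic $F_i$ defines a meromorphic section of $L$ that is a holomorphic frame near $\Gamma_i$. Define $G_i(z,w)$ by
\[
[x_i:x_{i+1}:x_{i+2}]=[z^4-4w^4:z:w].
\]
The ideal $(x_i,F_i)$ pulls back to a principal ideal. Hence $G_i$ lifts to a holomorphic map, of generic rank two, from a punctured neighbourhood of $0\in\mathbb C^2$ to $X$. It approaches $\Gamma_i$ as $(z,w)\to0$. Near the exceptional curves this follows from $x_ix_{i+2}^3/F_i=w^3$.

For a $\xi$-psh function $u$, the function $\Phi_i=(u-\log|F_i|)\circ G_i$ is psh and extends across $0$. For small $R$ put
\[
M_u(R)=\max_i\sup_{|z|,|w|\le R}\Phi_i .
\]
This is finite, nondecreasing and convex in $\log R$.

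Let $|z|=r^4$ and $|w|=r$, with $r$ small. Put $\zeta=(z^4-4w^4)/w=O(r^3)$, and solve
\[
z'^{\,3}(1-4\zeta^4)=z/w,\qquad w'=\zeta z' .
\]
Then $G_i(z,w)=G_{i+1}(z',w')$ and $|z'|,|w'|\le2r$. At this point $|F_{i+1}/F_i|=1/4+o(1)$ as $r\to0$. Therefore $\Phi_i(z,w)\le\Phi_{i+1}(z',w')-1$. The maximum principle on the bidisc $\{|z|\le r^4,\ |w|\le r\}$ gives $M_u(r^4)\le M_u(2r)-1$. Thus $M_u(R^5)\le M_u(R)-1$ for $R\le R_0$, where $R_0$ is independent of $u$. By iteration,
\begin{equation}\label{eqloglog}
M_u(R)\le\max u+C-\log_5|\log R|\qquad(R\le R_0).
\end{equation}
In particular $u$ is unbounded.

Since $L$ is big, there is $\sigma\le0$ with $\xi+\ddc\sigma\ge b\omega$ for some $b>0$. By convexity, $M_\sigma(R)\ge-C|\log R|$. Normalize $\max v=0$ and put $\tau=\varepsilon/b$. Then $u=(1-\tau)v+\tau\sigma\le0$ is $\xi$-psh, and
\[
M_u(R)\ge\min v-C-C\varepsilon|\log R| .
\]
Comparing this with \eqref{eqloglog} at $R=e^{-1/\varepsilon}$ proves the lemma.
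\end{proof}

\begin{proof}[Proof of Theorem \ref{thmexample}]
The upper bound is part of Theorem \ref{thmmain}. By \eqref{eqtrace}, $\chi_t\ge(1-t^{-1/3})\omega$ for large $t$. Lemma \ref{lemexample} gives $\osc\varphi_t\ge\frac13\log_5t-C$. The limit $\varphi_\infty$ is $\xi$-psh, and hence unbounded.
\end{proof}

\section{The dHYM flow}\label{secdhym}

We use two known facts. The function $\cot\theta_\omega$ is concave on the convex set $\{\theta_\omega<\pi\}$ \cite[Lemma 5.6]{GChen}. The dHYM flow from any $\varphi_0\in\cH_\pi$ exists for all time, and $\max\theta_\omega(\alpha_{\varphi_t})\le\max\theta_\omega(\alpha_{\varphi_0})$ \cite[Theorem 1.2 and Lemma 3.2]{FYZ}.

\begin{prop}\label{propdhymkey}
If $[\alpha]$ is semistable, then for every $\varepsilon\in(0,1]$ there is a smooth $u_\varepsilon$ with $\theta_\omega(\alpha_{u_\varepsilon})\le\theta_0+\varepsilon$ and $\|u_\varepsilon\|_\infty\le C\ell(\varepsilon)^{n-1}$.
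\end{prop}

\begin{proof}
Put
\[
k=1-\cot\theta_0,\qquad\chi=\alpha+k\omega,\qquad g(\mu)=\operatorname{arccot}(1/\mu-k),\qquad c=\theta_0,
\]
with $g(0)=0$. Then $Q_\omega(A)=\theta_\omega(A-k\omega)$ whenever $\omega>0$. By semistability, we may change $\alpha$ in its class so that $\chi$ is K\"ahler. The assertion is now \eqref{eqkey}, so we must verify \ref{G1}--\ref{G3} and Lemma \ref{lemtwist}.

We have $g(1)=c$ and $g'(\mu)=(\mu^2+(1-k\mu)^2)^{-1}$, which gives \ref{G1}. For $\omega>0$, all sublevel sets of $Q_\omega$ below $\pi$ are convex. By continuity the same holds for $\omega\ge0$, and by restriction to hyperplanes it holds for $P_\omega$. This gives \ref{G2}. Semistability gives forms in $[\alpha]$ whose angles are at most $\theta_0+o(1)$. Adding $\varepsilon\omega$ lowers the angle by at least $\varepsilon/C$ wherever it exceeds $\theta_0$, as in the proof of Lemma \ref{lemalg}\ref{a1}. This gives \ref{G3}.

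For Lemma \ref{lemtwist} we use \cite[Proposition 5.5]{GChen}, which says the following. Let $0<\theta'<\Theta'<\pi$ and $d\ge4$. There is $a_0=a_0(d,\theta',\Theta')>0$ with this property. Let $\alpha'$ be a closed form on a compact K\"ahler $d$-fold $(M',\omega')$, with total angle less than $\Theta'$ and with every sum of $d-1$ of its angles less than $\theta'$. Let $f>-a_0$ be smooth. Then the equation
\[
\operatorname{Re}(\alpha'_\varphi+\sqrt{-1}\omega')^d-\cot\theta'\operatorname{Im}(\alpha'_\varphi+\sqrt{-1}\omega')^d=f\,\omega'^{\,d}
\]
has a solution with the same angle bounds, provided that the two sides have the same nonnegative integral. These bounds define a convex set on which the equation is elliptic, so the solution is unique up to a constant.

Let $M,\omega,A_0,h$ be as in Lemma \ref{lemtwist}. To reach dimension at least four, we take the product with a flat complex two-dimensional torus $(T,\omega_T)$. Put $\tau=(\pi-\theta_0)/4$ and
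\[
\omega'=\omega+\omega_T,\quad\alpha'=A_0-k\omega+\cot\tau\,\omega_T,\quad\theta'=\theta_0+2\tau,\quad\Theta'=\theta_0+3\tau .
\]
When $f$ is pulled back from $M$, so is the solution, by uniqueness. After rescaling $f$ by $\sin^2\tau\sin\theta'$, we obtain $A\in[A_0]$ with
\[
P_\omega(A)<\theta_0,\qquad R\sin(\theta_0-Q_\omega(A))=f_0+a_1(h-1).
\]
Here $R=\prod_i(1+\lambda_i^2)^{1/2}$, the $\lambda_i$ are the eigenvalues of $\omega^{-1}(A-k\omega)$, $f_0\ge0$ is a constant, and $a_1\in(0,1/2]$ depends only on $p$ and $\theta_0$. All $\lambda_i>\cot\theta_0$, so $A\ge\omega$ and $R\le CA^p/\omega^p$.

Put $e=\theta_0-P_\omega(A)>0$, and let $\vartheta$ be the smallest of the angles $\operatorname{arccot}\lambda_i$. Then $a_1h\le R\sin(e-\vartheta)+1/2$ and $R\sin\vartheta\ge1$. If $e\le\pi/3$, then
\[
R\sin(e-\vartheta)=R\sin e\cos\vartheta-R\sin\vartheta\cos e\le Re-\tfrac12 .
\]
If $e>\pi/3$, then $R\sin(e-\vartheta)+1/2\le2R\le2Re$. In both cases $e\ge a_1h/(2R)\ge a\,h\,\omega^p/A^p$, with $a=a(p,\theta_0)>0$. This is Lemma \ref{lemtwist}.
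\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdhym}]
Write $m_\varphi=\operatorname{Im}(\alpha_\varphi+\sqrt{-1}\omega)^n$. In terms of the angles $\vartheta_i=\operatorname{arccot}\lambda_i$, its density is $\sin(\sum\vartheta_i)/\prod\sin\vartheta_i$. Hence $m_\varphi\ge\sin\Theta\,\omega^n$ whenever $\theta_\omega(\alpha_\varphi)\le\Theta$ and $\pi/2\le\Theta<\pi$.

Suppose that $[\alpha]$ is semistable. Comparison with the functions $u_\varepsilon$, as in \eqref{eqcomp}, gives $\varphi_t\ge-C(\log t)^{n-1}$. The functional with differential $w\mapsto\int w\,m_\varphi$ is constant along the flow. For $f=\varphi_t-\varphi_0$ this means $\int_0^1\int f\,m_{\varphi_0+sf}\,ds=0$. The angle is bounded away from $\pi$ on this segment, uniformly in $t$. Therefore $\int(f-\min f)\,\omega^n\le-C\min f$. The functions $f$ are uniformly quasi-psh, so $\|\varphi_t\|_\infty\le C(\log t)^{n-1}$.

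For the lower bound we use an auxiliary flow, which has the stronger concavity needed in Lemma \ref{lemflow}. Given $\varphi_0\in\cH_\pi$, choose $\tau>0$ with $\tau+\max\{\theta_0,\max\theta_\omega(\alpha_{\varphi_0})\}<\pi$. Let $(T,\omega_T)$ be a flat elliptic curve. Run the dHYM flow from $\varphi_0$ on $X\times T$, with the forms $\alpha+\cot\tau\,\omega_T$ and $\omega+\omega_T$. By uniqueness the solution $\phi_t$ is a function on $X$. It satisfies
\[
\dot\phi_t=\cot(\theta_\omega(\alpha_{\phi_t})+\tau)-\cot(\theta_0+\tau)=\tilde c-F(\phi_t),
\]
where
\[
F(\phi)=\frac{1+\cot^2\tau}{\cot\theta_\omega(\alpha_\phi)+\cot\tau},\qquad\tilde c=\frac{1+\cot^2\tau}{\cot\theta_0+\cot\tau}.
\]
The preceding paragraph, applied on $X\times T$ with the pullbacks of the $u_\varepsilon$, gives $\|\phi_t\|_\infty\le C(\log t)^{n-1}$. The function $1/F$ is positive and concave on $\{\theta_\omega<\pi-\tau\}$, and $F(u_\varepsilon)\le\tilde c+C\varepsilon$ for small $\varepsilon$. These are the only properties used in the proof of \eqref{eqtrace}. Hence
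\[
\theta_\omega(\alpha_{\phi_t})\le\theta_0+t^{-1/3}\quad\text{for large }t .
\]

Now
\[
d\cJ_{\rm dHYM}(\phi)(w)=\sin\theta_0\int w\,(\cot\theta_0-\cot\theta_\omega(\alpha_\phi))\,m_\phi .
\]
Since $\dot\phi_t$ has the sign of $\cot\theta_\omega(\alpha_{\phi_t})-\cot\theta_0$, the functional decreases along $\phi_t$. The signed measure in this formula has total mass zero. As in Lemma \ref{lemlip}, it follows that
\[
|\cJ_{\rm dHYM}(u)-\cJ_{\rm dHYM}(v)|\le C\varepsilon\|u-v\|_\infty
\]
when $\varepsilon$ is small and the angles of $\alpha_u$ and $\alpha_v$ are at most $\theta_0+\varepsilon$. Thus $\cJ_{\rm dHYM}(u_{2^{-j}})$ converges to a finite number $\cJ_*$, which is independent of $\varphi_0$ and $\tau$. Moreover $\cJ_{\rm dHYM}(\phi_{8^j})\to\cJ_*$. We conclude that $\cJ_{\rm dHYM}(\varphi_0)\ge\cJ_*$.

Finally, for any dHYM flow starting in $\cH_\pi$, the time average $u=\frac1t\int_0^t\varphi_s\,ds$ satisfies $\cot\theta_\omega(\alpha_u)\ge\cot\theta_0+(\varphi_t-\varphi_0)/t$ by concavity. So $\liminf\|\varphi_t\|_\infty/t=0$ implies that $[\alpha]$ is semistable.
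\end{proof}

\begin{remark}
The growth estimate is again optimal on surfaces. Take $X$ and $\xi$ from Subsection \ref{secexample}. Rescale $\omega$ so that $[\xi]^2=(1+\cot^2\theta_0)[\omega]^2$, and put $\alpha=\xi+\cot\theta_0\,\omega$. Then $[\alpha]$ is semistable. The time average $u$ above satisfies $\xi+Ct^{-1}(\log t)\,\omega+\ddc u\ge0$. By Lemma \ref{lemexample}, $\max_{s\le t}\osc\varphi_s\ge C^{-1}\log t$ for large $t$.
\end{remark}

\end{document}
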